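\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ytop}{y_{\mathrm{top}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
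\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}

\title[Categorical Torelli theorem for complete intersections]{Deformations of the Serre algebra and categorical Torelli theorem for complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth Fano complete intersection of dimension at least three and index $r$, and let $d$ be the largest degree of its equations. Assume $d\nmid r$. We prove that the Kuznetsov component $\Ku(X)$, without its rotation functor, determines $X$ if the ambient variety is a projective space and $d\geq3$. The same holds in every rational homogeneous variety of Picard rank one if $d\geq 5$. There is no genericity assumption and no bound on the index or the codimension. The proof uses first order deformations of the product on the Serre algebra. These distinguish the equations of $X$ from the Jacobian relations.
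\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. A smooth Fano variety $X$ is determined by its derived category, by a theorem of Bondal and Orlov \cite{BO}. If $-K_X=rH$ with $H$ ample, this category contains an exceptional collection of $r$ line bundles, whose orthogonal
$$\Ku(X)=\langle\cO_X,\cO_X(H),\dots,\cO_X((r-1)H)\rangle^{\perp}$$
is the Kuznetsov component. The \emph{categorical Torelli problem}, first solved for cubic threefolds in \cite{BMMS}, asks whether $\Ku(X)$ still determines $X$.

The category $\Ku(X)$ has a rotation functor $T$, and its Serre functor is $S=T^{-r}[\dim X]$. The pair $(\Ku(X),T)$ is known to determine $X$ in great generality \cite{HR,Pir,LZa}. The difficulty is that an equivalence is only known to commute with $T^r$. For a hypersurface of degree $d$ one also has $T^d=[2]$. Lin and Zhang \cite{LZ} used this relation to find the Jacobian ring inside the \emph{Serre algebra} $\bigoplus_{i,j}\Hom(\Id,S^i[j])$ when $\gcd(r,d)=1$. In higher codimension, and in other ambient varieties, this periodicity is lost. In this article we show how to do without it.

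\subsection{Main results}
Let $X$ be a smooth Fano variety with $-K_X=rH$, and let $A=\bigoplus_{j\geq0}H^0(X,\cO_X(jH))$. Recall that a standard graded algebra $B$ is \emph{Koszul} if its residue field has a linear free resolution.

\begin{defn}\label{def_pres}
A \emph{presentation of degree $d$} of $(X,H)$ is a graded isomorphism $A\cong B/(f_1,\dots,f_c)$, where $B$ is a standard graded commutative algebra and $f_1,\dots,f_c$, $c\geq1$, is a regular sequence of degrees $d_1\leq\dots\leq d_c=d$. We require one of the following.
\begin{itemize}
\item[(P)] $B$ is a polynomial ring, $d_1\geq2$ and $d\geq3$.
\item[(K)] $B$ is Koszul, $d_1\geq3$ and $d\geq5$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm_main}
Let $X,X'$ be smooth Fano varieties of dimension $n\geq3$, with $-K_X=rH$ and $-K_{X'}=rH'$. Suppose that they have presentations of degrees $d$ and $d'$, and that $d\nmid r$. If there is a Fourier--Mukai equivalence $\Ku(X)\simeq\Ku(X')$, then $(X,H)\cong(X',H')$.
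\end{thm}

The two varieties are not assumed to have the same multidegree or the same ambient variety. The most familiar cases are the following.

\begin{cor}\label{cor_main}
The categorical Torelli theorem holds for all smooth members of the following families of Fano varieties of dimension at least three.
\begin{enumerate}
\item Complete intersections of degrees $2\leq d_1\leq\dots\leq d_c=d$ in $\PP^{N-1}$, where $d\geq3$ and $d\nmid N-\sum d_i$.
\item Complete intersections of degrees $1\leq d_1\leq\dots\leq d_c=d$ in a rational homogeneous variety of Picard rank one and index $N$, where $d\geq5$ and $d\nmid N-\sum d_i$.
\end{enumerate}
\end{cor}

For example, this covers intersections of a quadric and a cubic of dimension $n\not\equiv2\pmod 3$. It also covers Fano hypersurfaces of degree $d\geq5$ in $\mathrm{Gr}(k,N)$ with $d\nmid N$. In all cases $\Ku(X)$ is the orthogonal of the $r$ line bundles above.

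\begin{rem}
Theorem~\ref{thm_main} does not settle the problem for every Fano complete intersection. We do not treat the case $d\mid r$, nor intersections of quadrics. The condition $d\nmid r$ cannot simply be removed, since cubic fourfolds, where $d=r=3$, can have non-isomorphic Fourier--Mukai partners \cite{Per}.
\end{rem}

The proof goes as follows. Put $e=\gcd(r,d)$, so that $2e\leq d$, and put $W=\sum y_if_i\in B[y_1,\dots,y_c]$. For suitable $a$, the functions $y_c^aq$ with $q\in A_e$ define elements of the Serre algebra. Their relations include the equations of $X$ in its $e$-th Veronese embedding. They also include Jacobian relations $v(W)=0$, where $v$ is a vector field, and the two kinds have to be separated.

We deform the Serre algebra to first order in the direction of one of its own elements $\eta$. An equivalence respects this operation. The relation $v(W)=0$ becomes
$$v(W)+t\,v(\eta)=0.$$
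The inequality $2e\leq d$ leaves very little ambiguity in the term $v(\eta)$, so the category remembers how $v$ acts on $A_e$. The equations of $X$ are the relations for which this action is scalar.

\subsection{Related work}
For hypersurfaces in $\PP^{N-1}$, Corollary~\ref{cor_main}(1) is known. It was proved in \cite{LZ} for $\gcd(d,N)=1$, and by Lin, Rennemo and Zhang \cite{LRZ} for $d\nmid N$ apart from one series of quartics. That series was recently settled in \cite{LZb} by reduction to a general quartic. Our argument treats these cases uniformly.

Beyond hypersurfaces, the closest result is the main theorem of \cite{LZa}. It shows that $(\Ku(X),T)$ determines $X$ when $H$ is very ample and $r\leq n-2$. For the complete intersections considered here, it gives a statement about $\Ku(X)$ alone when $r=1$. Theorem~\ref{thm_main} removes the rotation functor for every index not divisible by $d$.

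Several ingredients come from earlier work. The use of natural transformations to recover equations is due to Huybrechts and Rennemo \cite{HR}, following Donagi \cite{Don}. Quadrics of small rank are used to recognize Veronese varieties in \cite{CG,LZb}. The idea of differentiating a Jacobian ring when the ring itself is hard to use appears, in Hodge theory, in the work of Voisin \cite{Voi}. The potential $W$ is the usual one attached to a complete intersection, see \cite{Isi}. The invariance of the Hochschild cochain complex is due to Keller \cite{Kel03}.

\subsection{Organization of the article}
In Section~\ref{sec_dg} we pass from an equivalence of Kuznetsov components to a comparison of Hochschild complexes. In Section~\ref{sec_serre} we compute the part of their cohomology that we need. Section~\ref{sec_def} studies first order deformations. Theorem~\ref{thm_main} and Corollary~\ref{cor_main} are proved in Section~\ref{sec_torelli}.

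\section{dg categories of graded singularities}\label{sec_dg}

By Kodaira vanishing, $A$ is a normal Gorenstein domain of dimension $n+1$, with $\omega_A=A(-r)$. It is smooth away from the irrelevant ideal $\fm$. Write $k=A/\fm$, and let
$$\cD=D^b(\mathrm{gr}\,A)/\Perf(\mathrm{gr}\,A)$$
be the dg category of graded singularities, with twist functor $T=(1)$. Orlov's theorem \cite{Orl09} identifies $\cD$ with the dg enhancement of $\Ku(X)$. Graded local duality gives an isomorphism of quasi-functors
\begin{equation}\label{eq_serre}
S\cong T^{-r}[n];
\end{equation}
see \cite{Aus,Buc}, and \cite{KP,LZa} for the geometric form of this formula.

\subsection{Hochschild complexes with weights}
A \emph{weighted} dg category is a dg category whose morphism complexes have an additional $\Z$-grading, called weight, compatible with differential and composition. Its Hochschild cochain complex $C(\cA)$ is the direct sum over $w$ of the complexes of cochains of weight $w$. It carries the brace operations \cite{GV}, from which the cup product and the Gerstenhaber bracket are built. Restriction to a full subcategory commutes with all these operations.

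We use the following result of Keller \cite[Section 4]{Kel03}; see also \cite[Section 4]{LV}. Its proof applies weight by weight.

\begin{thm}\label{thm_keller}
Let $M$ be an $\cA$--$\cB$-bimodule, and let $\cG$ be the upper triangular dg category obtained by gluing $\cA$ and $\cB$ along $M$. Up to shift, the cone of the restriction $C(\cG)\to C(\cB)$ is quasi-isomorphic to
$$C\big(\cA,\Cone(\cA\to\REnd_{\cB}M)\big).$$
The same holds with $\cA$ and $\cB$ interchanged.
\end{thm}

We call two weighted dg categories \emph{linked} if their Hochschild complexes are joined by a zigzag of restriction maps which are quasi-isomorphisms in all weights $<-r$. By Theorem~\ref{thm_keller}, weighted Morita equivalent categories are linked.

For a weighted dg algebra $\Lambda$, let $\Lambda\#r$ be the weighted dg category with object set $\Z/r$ and morphisms
$$\Hom(i,j)=\bigoplus_{w\equiv j-i\ (\mathrm{mod}\ r)}\Lambda_w.$$
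Its total algebra is the skew group algebra $\Lambda\rtimes\mu_r$.

\begin{prop}\label{prop_link}
Suppose that $X$ and $X'$ have the same $n$ and $r$, and that there is a Fourier--Mukai equivalence $\Ku(X)\simeq\Ku(X')$. Then $A\#r$ and $A'\#r$ are linked.
\end{prop}

\begin{proof}
Let $\cD_r$ be the dg orbit category of $\cD$ by $T^r$. Its morphism complexes are $\bigoplus_{w\in r\Z}\Hom(M,T^wN)$, weighted by $w$. Up to weighted Morita equivalence it depends only on $\cD$ and on the isomorphism class of the quasi-functor $T^r$; see \cite{Kel05}. An equivalence commutes with Serre functors. Hence $\cD_r$ and $\cD'_r$ are linked, by \eqref{eq_serre}. It remains to link $A\#r$ with $\cD_r$.

Put $E=\REnd_A(k)$. Its cohomology has weights $\leq0$, and we choose a model concentrated in these weights. Since $A$ is connected and locally finite, Koszul duality gives $A\simeq\REnd_E(k)$. So Theorem~\ref{thm_keller} links $A\#r$ with $E\#r$.

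Let $\cT\subset D^b(\mathrm{gr}\,A)$ be the thick subcategory generated by the modules $k(i)$. Its orbit category $\cT_r$ is weighted Morita equivalent to $E\#r$. Since the singularity is isolated, the functor $\cT/(\cT\cap\Perf)\to\cD$ is fully faithful and surjective up to direct summands; this is the graded form of \cite[Section 2]{Orl11}. Thus $\cT_r\to\cD_r$ is a localization, up to Morita equivalence.

Apply Theorem~\ref{thm_keller} to the $(E\#r)$--$\cD_r$-bimodule given by this functor. One restriction is a quasi-isomorphism, because the functor is a localization. The cone of the other is, up to shift, the Hochschild complex of $E\#r$ with coefficients in the cone of the map from $\RHom_A(k,k)$ to its stable version. By \cite[Chapter 6]{Buc}, the latter cone is a shift of
$$\RHom_A(k,A)\otimes^L_Ak\simeq (k\otimes^L_Ak)(r)[-n-1].$$
It is acyclic in weights $<-r$. The inputs of a cochain have weights $\leq0$, so a cochain of weight $<-r$ takes values in weights $<-r$. Hence this Hochschild complex is acyclic in weights $<-r$.
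\end{proof}

\begin{rem}
The weight $-jr$ part of $\HH^*(\cD_r)$ is assembled from the invariants and coinvariants of the action of $S$ on $\Hom^*(\Id,S^j[-jn])$. So $\HH^*(\cD_r)$ is a version of the Serre algebra of \cite{LZ}. We use this version because it is computed by a Hochschild complex, which can be deformed.
\end{rem}

\section{Serre algebra in low charge}\label{sec_serre}

Fix a presentation of degree $d$ and assume $n\geq3$. In this section we do not assume $d\nmid r$.

\subsection{A model for the section ring}
Put $B_j$ in cohomological degree $0$ and weight $j$. Let $y_i$ be a variable of degree $2$ and weight $-d_i$, and put $W=\sum_iy_if_i$. We call the elements of $B[y]$ \emph{functions}. The \emph{order} of a function is its degree in the variables $y_i$.

An element of cohomological degree $i$ and weight $w$ is said to have \emph{charge} $w+id/2$. Thus $B_j$ has charge $j$, the variable $y_i$ has charge $w_i:=d-d_i\geq0$, and $W$ has charge $d$. We write $\ytop$ for the set of variables $y_i$ with $d_i=d$. The functions of charge zero form the ring $\C[\ytop]$.

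Let $\fA$ be the Clifford algebra over $B[y]$ with odd generators $\epsilon_i$ and $\epsilon_i^*$, of degrees $-1$ and $1$ and weights $d_i$ and $-d_i$. The only non-zero supercommutators of generators are $[\epsilon_i,\epsilon_i^*]=1$. The element
$$D=\sum_i(f_i\epsilon_i^*+y_i\epsilon_i)$$
has central square $W$, so $[D,-]$ is a differential on $\fA$. It sends $\epsilon_i$ to $f_i$ and $\epsilon_i^*$ to $y_i$. As a complex, $\fA$ is the tensor product of the Koszul algebra $\widetilde A=B[\epsilon]$ and of $\C[y,\epsilon^*]\simeq\C$. So we have quasi-isomorphisms of weighted dg algebras
$$A\longleftarrow\widetilde A\longrightarrow\fA.$$

Functions are central and closed in $\fA$, so they are Hochschild cocycles with no inputs. Let $v$ be a homogeneous $\C$-linear derivation of $B[y]$. Extend it to a derivation $\tilde v$ of $\fA$ killing all $\epsilon_i$ and $\epsilon_i^*$. We have $[D,\tilde v(D)]=v(W)$, and the commutator of $\tilde v$ with $[D,-]$ is $[\tilde v(D),-]$. Hence, with the appropriate sign, the cochain $c(v)=\tilde v(D)\pm\tilde v$ satisfies
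\begin{equation}\label{eq_cv}
\delta c(v)=v(W),\qquad [c(v),z]=\pm v(z)\quad\text{for every function }z.
\end{equation}
Here $\delta$ is the Hochschild differential. The signs are independent of $v$ and $z$, since both have even degree.

\subsection{The computation}
Let $J\subset A[y]$ be the ideal generated by the elements $\sum_iy_iv(f_i)$ with $v\in\Der(B,A)$, and put $R=A[y]/J$. Derivations of $B$ have weight $\geq-1$, so
\begin{equation}\label{eq_lowR}
R=A[y]\quad\text{in charge }\leq d-2.
\end{equation}
Every $v\in\Der(B,A)$ of weight $\leq0$ lifts to a derivation of $B$. This is clear in case (P). In case (K) it holds because $B$ has quadratic relations and $B_j=A_j$ for $j\leq2$. Also $f_i=\partial W/\partial y_i$. Therefore a function of charge $\leq d$ vanishes in $R$ if and only if it equals $v(W)$ for a derivation $v$ of $B[y]$.

For $g\in\mu_r$, let $A_g$ be the diagonal bimodule twisted by the scalar action of $g$. The usual formula for a skew group algebra gives
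\begin{equation}\label{eq_skew}
\HH^*(A\#r)=\bigoplus_{g\in\mu_r}\ \bigoplus_{w\in r\Z}\HH^*(A,A_g)_w.
\end{equation}
The summand $g=1$ is a subalgebra. Functions and cochains $c(v)$ of weight divisible by $r$ define cochains of $\fA\#r$, and \eqref{eq_cv} remains true there.

\begin{prop}\label{prop_low}
\leavevmode
\begin{enumerate}
\item If $g\neq1$, then $\HH^*(A,A_g)$ vanishes in charge $\leq d/2$.
\item Functions induce a ring homomorphism $R\to\HH^{\mathrm{even}}(A)$. It is injective in charge $\leq d$ and bijective in charge $\leq d/2$.
\item Every class in $\HH^{\mathrm{odd}}(A)$ of charge $\leq d/2$ is represented by $c(v)$, for a derivation $v$ of $B[y]$ with $v(W)=0$.
\item There are no non-zero classes of negative charge.
\end{enumerate}
\end{prop}

We need an elementary lemma for the cases $d=3,4$.

\begin{lem}\label{lem_partials}
In case (P), let $V$ be the space of constant vector fields. Then the map $V\otimes\C[\ytop]\to A[y]$, $v\mapsto v(W)$, is injective.
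\end{lem}

\begin{proof}
It suffices to prove injectivity after specializing $\ytop$ to a general value. This gives a general linear combination $f$ of the equations of degree $d$. Let $I_0$ be the ideal generated by the equations of smaller degree, and let $L\subset V$ be the space of constant vector fields preserving $I_0$. We have to show that $v(f)\notin I_0$ for $0\neq v\in L$.

Translations by $L$ preserve the affine zero locus of $I_0$, so $I_0$ vanishes on $L$. It is therefore enough to show that $f|_L$ has no critical point other than the origin. If $I_0=0$, this follows from Bertini's theorem and the smoothness of $X$. Otherwise, for $0\neq v\in L$ we have $v(f_1)=0$ for degree reasons. So the differential of $f_1$ vanishes at the point $v$, and $[v]\notin X$ because $X$ is smooth. Hence the equations of degree $d$ have no common zero on $\PP(L)$, and Bertini's theorem applies again.
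\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_low}]
The dg algebra $\widetilde A\otimes_B\widetilde A$ is an exterior algebra over $\widetilde A$ on the cycles $\epsilon_i\otimes1-1\otimes\epsilon_i$. Killing them by divided power variables gives a resolution of the diagonal bimodule $\widetilde A$. Filter it by the number of divided power variables. Since
$$\RHom_{\widetilde A\otimes\widetilde A}(\widetilde A\otimes_B\widetilde A,A_g)=\RHom_{B\otimes B}(B,A_g),$$
we obtain a $\C[y]$-linear spectral sequence
\begin{equation}\label{eq_ss}
\HH^q(B,A_g)\otimes\C[y]\ \Longrightarrow\ \HH^*(A,A_g).
\end{equation}
It converges, since the filtration is finite in each cohomological degree. Its differentials lower $q$ by an odd number and raise the charge by $d/2$.

Let $g=1$. The row $q=0$ is the relative Hochschild cohomology $\HH^*(A/B)=A[y]$. Its variables agree, up to sign, with the central elements $y_i\in\fA$. Indeed, call them $z_i$ for the moment. With coefficients in $\fA$, the relative cohomology is computed by $\fA[z]$ with differential $[D,-]+\sum z_i[\epsilon_i,-]$, and the differential of $\epsilon_i^*$ is $y_i+z_i$.

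The first differential from the row $q=1$ is the Jacobi--Zariski map $v\mapsto\sum y_iv(f_i)$. Its cokernel is $R$, which gives the homomorphism in (2). In case (P), the whole first page is the Koszul complex $\wedge^\bullet V\otimes A[y]$ of the partial derivatives of $W$; compare \cite{BR}.

The minimal bimodule resolution of $B$ is linear, so $\HH^q(B,A_g)$ has weights $\geq-q$. Hence
\begin{equation}\label{eq_row}
\text{row $q$ of \eqref{eq_ss} has charge }\geq q(d/2-1).
\end{equation}
This proves (4).

For $g\neq1$, the homology of $B\otimes^L_{B\otimes B}A_g$ is killed by $\fm$. As $A$ has depth $n+1$, it follows that $\HH^q(B,A_g)=0$ for $q\leq n$. Since $(n+1)(d/2-1)\geq2d-4>d/2$, this proves (1).

For $g=1$, we claim that after the first differential the rows $q\geq2$ vanish in charge $\leq d/2$. For $d\geq5$ this follows from \eqref{eq_row}. For $d=3,4$ we are in case (P), and the only terms in question are of the form $\wedge^qV\otimes\C[\ytop]$. The first differential is injective on them by Lemma~\ref{lem_partials}. This proves the claim. So in charge $\leq d/2$ all even classes come from row $0$, and in charge $\leq d$ only row $1$ maps non-trivially to row $0$. This proves (2).

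Finally, fix an odd degree and a weight, of charge $\leq d/2$. Let $Z$ be the corresponding part of the kernel of $\Der(B,A)[y]\to A[y]$. By the claim, this part of $\HH^*(A)$ has dimension at most $\dim Z$. An element $v\in Z$ lifts to $\Der(B)[y]$, and then $v(W)=\sum a_if_i$ for some functions $a_i$. The derivation $\hat v=v-\sum a_i\,\partial/\partial y_i$ kills $W$, so $c(\hat v)$ is a cocycle. We make these choices linearly in $v$.

For $x\in B_1$, the bracket of $c(\hat v)$ with $x$ is $\pm v(x)$, which has charge $\leq1$. By (2) and \eqref{eq_lowR}, these brackets all vanish in cohomology only if $v=0$. So $v\mapsto[c(\hat v)]$ is injective, hence bijective. This proves (3).
\end{proof}

\begin{lem}\label{lem_nil}
An element of $A[y]$ of positive order has nilpotent image in $\HH^*(A)$ if and only if it lies in $\fm A[y]$.
\end{lem}

\begin{proof}
The order one part of $R$ embeds in the module of first order deformations of $A$. This module has finite length, so a power of $\fm$ kills every $y_i$ in $R$. Conversely, the homomorphism $\HH^*(A)\to\Ext^*_A(k,k)$ kills $\fm$ and sends the $y_i$ to the cohomology operators of $B\to A$. As $f_i\in B_{+}^2$, the Shamash resolution of $k$ is minimal \cite{Sha}. So $\C[y]$ embeds in $\Ext^*_A(k,k)$.
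\end{proof}

\section{First order deformations of the Serre algebra}\label{sec_def}

From now on, $X$ and $X'$ are as in Theorem~\ref{thm_main}. Primes denote the objects attached to $X'$. Let $\sH$ be the part of $\HH^*(\fA\#r)$ of weight $<-r$. It is an algebra without unit. Proposition~\ref{prop_link} gives an algebra isomorphism
$$\varphi:\sH'\longrightarrow\sH$$
which preserves degree and weight.

By Proposition~\ref{prop_low}, the integer $d$ is the largest value of $-2w/i$ over the non-zero classes of $\sH$ of degree $i$ and weight $w$. It is attained by powers of $y_c$. Hence $d=d'$, and $\varphi$ preserves charge.

Put $e=\gcd(r,d)$. Since $d\nmid r$, we have
$$2e\leq d\qquad\text{and}\qquad e\leq d-2.$$
By Proposition~\ref{prop_low}, \eqref{eq_lowR} and \eqref{eq_skew}, the even classes of charge $\leq e$ in $\sH$ are exactly the elements of $A[y]$ of charge $\leq e$ whose weight is divisible by $r$ and is less than $-r$. We use this identification without further comment.

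Fix an integer $a\geq e$ such that $e-ad$ is divisible by $r$ and is less than $-r$. We call a function \emph{basic} if it has order $a$ and charge $e$. Its weight is then $e-ad$. Two basic functions $\xi\in B[y]$ and $\xi'\in B'[y']$ \emph{correspond} if $\varphi$ maps the class of $\xi'$ to the class of $\xi$. Every basic function on either side corresponds to some basic function on the other side.

\begin{prop}\label{prop_compare}
Let $(\xi_\alpha,\xi'_\alpha)$ and $(\eta_i,\eta'_i)$ be two finite families of pairs of corresponding basic functions. There are elements $o_{\alpha i}\in\C[\ytop]$, all zero if $2e<d$, with the following property.

Let $b$ be a homogeneous polynomial over $\C$ of degree $j$, with $1\leq j\leq d/e$. Suppose that $b(\xi')=v'(W')$ for a homogeneous derivation $v'$ of $B'[y']$ of charge $je-d$. Then there is a derivation $v$ of $B[y]$, of the same charge, such that $b(\xi)=v(W)$ and
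\begin{equation}\label{eq_compare}
v(\eta_i)-\varphi\big(v'(\eta'_i)\big)=\sum_\alpha o_{\alpha i}\,(\partial_\alpha b)(\xi)\qquad\text{in }A[y],\text{ for all }i.
\end{equation}
\end{prop}

Here $v$ and $v'$ are taken in the degree and weight prescribed by the equations $b(\xi)=v(W)$ and $b(\xi')=v'(W')$. It will be important that the $o_{\alpha i}$ do not depend on $b$.

\begin{proof}
We first recall a general construction. Let $\cA$ be a weighted dg category with structure cochain $\mu$, and let $\eta_i$ be Hochschild cocycles of even degree and of weight $<-r$. Let $t_i$ be parameters, with all products $t_it_l=0$, such that $t_i\eta_i$ has degree $2$ and weight $0$. Then $\mu_\eta=\mu+\sum t_i\eta_i$ is a first order deformation of $\cA$ as a curved $A_\infty$-category.

Its Hochschild complex over the ring of parameters is $C(\cA)\oplus\bigoplus_it_iC(\cA)$. The differential is $[\mu_\eta,-]$, and the product is given by the brace $\mu_\eta\{-,-\}$. Let $\sH_\eta$ be its cohomology algebra in weights $<-r$. In these weights there is an exact sequence
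\begin{equation}\label{eq_les}
\HH^{*-1}(\cA)\xrightarrow{\ \sum t_i[\eta_i,-]\ }\bigoplus_it_i\HH^*(\cA)\longrightarrow\sH_\eta\longrightarrow\HH^*(\cA).
\end{equation}
Changing the $\eta_i$ by coboundaries gives a gauge equivalent deformation. Hence it gives an isomorphic algebra, compatibly with \eqref{eq_les}. The construction commutes with restriction to full subcategories. Since the $t_i$ have positive weight, \eqref{eq_les} only involves $\HH^*(\cA)$ in weights $<-r$.

We can therefore transport the construction along the zigzag linking $\fA'\#r$ and $\fA\#r$. For the functions $\eta_i$ and $\eta'_i$ of the statement, we obtain an algebra isomorphism
$$\widetilde\varphi:\sH'_{\eta'}\longrightarrow\sH_\eta$$
which is compatible with $\varphi$ on the other terms of \eqref{eq_les}.

The $\eta_i$ are cochains with no inputs. So every function $z$, of weight divisible by $r$ and less than $-r$, remains a cocycle in the deformed complex. Its class $\langle z\rangle\in\sH_\eta$ is multiplicative in $z$. Applying the deformed differential to $c(v)$ and using \eqref{eq_cv}, we get
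\begin{equation}\label{eq_defrel}
\langle v(W)\rangle=-\sum_it_i\,v(\eta_i),
\end{equation}
after replacing all $t_i$ by $-t_i$ if necessary. The same holds for $X'$.

The classes $\widetilde\varphi\langle\xi'_\alpha\rangle$ and $\langle\xi_\alpha\rangle$ have the same image in $\sH$. So
$$\widetilde\varphi\langle\xi'_\alpha\rangle=\langle\xi_\alpha\rangle+\sum_it_i\,o_{\alpha i}$$
for some even classes $o_{\alpha i}\in\sH$. The parameter $t_i$ has charge $d-e$, so $o_{\alpha i}$ has charge $2e-d\leq0$. By Proposition~\ref{prop_low}, it lies in $\C[\ytop]$, and it vanishes if $2e<d$.

Now let $b(\xi')=v'(W')$. This function is zero in $\sH'$, so $b(\xi)$ is zero in $\sH$. Its charge is $je\leq d$, so it is zero in $R$. Hence $b(\xi)=v(W)$ for some derivation $v$. Apply $\widetilde\varphi$ to $\langle b(\xi')\rangle$ and use \eqref{eq_defrel} on both sides. We find that
$$\sum_it_i\Big(v(\eta_i)-\varphi\big(v'(\eta'_i)\big)-\sum_\alpha o_{\alpha i}(\partial_\alpha b)(\xi)\Big)$$
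is zero in $\sH_\eta$. By \eqref{eq_les}, it equals $\sum t_i[\eta_i,\kappa]$ for an odd class $\kappa\in\sH$ of charge $je-d/2\leq d/2$.

By parts (1) and (3) of Proposition~\ref{prop_low}, $\kappa$ is represented by $c(v_0)$ with $v_0(W)=0$. Replacing $v$ by $v\pm v_0$ does not change $v(W)$, and makes \eqref{eq_compare} hold in $\sH$. Both sides have charge $(j+1)e-d\leq e$, so it holds in $A[y]$.
\end{proof}

The next lemma explains how \eqref{eq_compare} will be used. Put $F=\C(y_1,\dots,y_c)$, and regard $A[y]$ as a subring of $A\otimes F$.

\begin{lem}\label{lem_rank}
Let $p,p_1\in\C[\ytop]$ with $p\neq0$, and let $v$ be a derivation of $B[y]$ of charge $\leq0$. Let $\rho$ be the dimension of the $F$-span of the elements
$$v(pq)-p_1q\in A\otimes F,\qquad q\in B_e.$$
Suppose that $\rho=0$, or that $e\geq2$ and $\rho\leq3$. Then $\rho=0$, and $v(W)=0$ in $A[y]$.
\end{lem}

\begin{proof}
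For charge reasons, $v(p)\in\C[\ytop]$. Let $\mathbf e$ be the Euler derivation of $B$, and consider the derivation
$$\theta=v|_B+\frac{v(p)-p_1}{ep}\,\mathbf e:\ B\longrightarrow A\otimes F.$$
For $q\in B_e$ we have $p\,\theta(q)=v(pq)-p_1q$. We claim that $\theta=0$.

Otherwise, extend scalars to $\overline F$ and consider the polynomial map
$$B_1\otimes\overline F\longrightarrow A\otimes\overline F,\qquad\ell\longmapsto\theta(\ell^e)=e\,\ell^{e-1}\theta(\ell).$$
It is non-zero, since $B_1=A_1$ and $A\otimes\overline F$ is a domain. So $\rho\neq0$, and therefore $e\geq2$. In the normal graded domain $A\otimes\overline F$, a non-zero element has finitely many divisors up to scalars. Hence our map has finite fibres over non-zero values. Its image then spans a space of dimension at least $\dim A_1\geq n+1\geq4$. This contradicts $\rho\leq3$.

Thus $\theta=0$. So $\rho=0$, and $v|_B$ is an $F$-multiple of $\mathbf e$ as a map to $A\otimes F$. In particular each $v(f_i)$ is zero in $A\otimes F$. Hence $v(W)=\sum_i\big(y_iv(f_i)+v(y_i)f_i\big)$ is zero there too.
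\end{proof}

\section{Categorical Torelli theorem for Fano complete intersections}\label{sec_torelli}

Let $m$ be the number of variables in $\ytop$. For a multi-index $I$ in the remaining variables, put $w(I)=\sum I_iw_i$. Note that $w(I)\geq|I|$. The part of $A[y]$ of charge $e$ and order $a_1\geq e$ is
\begin{equation}\label{eq_basic}
\bigoplus_I\ y^I\,\C[\ytop]_{a_1-|I|}\otimes A_{e-w(I)}.
\end{equation}
We first show that $\varphi$ preserves the summand $I=0$. Put $s=r/e$.

\begin{prop}\label{prop_psi}
There is a linear isomorphism $\psi:A'_e\to A_e$ with the following property. For every $p'\in\C[\ytop']$ of order $a+ls$, $l\geq0$, there is $p\in\C[\ytop]$ such that
$$\varphi(p'q')=p\,\psi(q')\qquad\text{for all }q'\in A'_e.$$
\end{prop}

\begin{proof}
The even part of $\sH$ of charge zero is $\bigoplus_{l\geq1}\C[\ytop]_{ls}$. So $m=m'$, and $\varphi$ induces an isomorphism of the two projective spaces $\PP^{m-1}$.

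\emph{Case $m\geq2$.} The spaces \eqref{eq_basic} with $a_1=a+ls$ form a graded module over this Veronese ring. The associated sheaf is
$$\bigoplus_IA_{e-w(I)}\otimes\cO_{\PP^{m-1}}(a-|I|),$$
and the module is recovered by taking sections of its twists. The map $\varphi$ induces an isomorphism between this sheaf and its primed version. There are no non-zero maps $\cO(a)\to\cO(a-|I|)$ for $I\neq0$. So the isomorphism identifies $A'_e\otimes\cO(a)$ with $A_e\otimes\cO(a)$, by a constant matrix $\psi$. This proves the statement.

\emph{Case $m=1$.} Write $y$ and $y'$ for the top variables, and $u$ for the remaining variables $y_i$. By Lemma~\ref{lem_nil}, the space $M=\varphi(y'^aA'_e)$ lies in the sum of the summands of \eqref{eq_basic} with $w(I)<e$. In particular, its elements have degree less than $e$ in $u$. We claim that $M=y^aA_e$. If $e=1$, this follows at once, using the same argument for $\varphi^{-1}$. So let $e\geq2$.

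Take non-zero $\ell_0,\ell\in B'_1$. Put $\xi'_\alpha=y'^a\ell_0^{e-\alpha}\ell^\alpha$ for $0\leq\alpha\leq e$, and choose corresponding functions $\xi_\alpha$. Let the $\eta_i$ be a basis of $y^aB_e$, and choose corresponding functions $\eta'_i$. For $0<\alpha<e$, apply Proposition~\ref{prop_compare} to the identity
$$\xi'_{\alpha-1}\xi'_{\alpha+1}-(\xi'_\alpha)^2=0,$$
with $v'=0$. We obtain $\xi_{\alpha-1}\xi_{\alpha+1}-\xi_\alpha^2=v(W)$, where all $v(\eta_i)$ lie in the $F$-span of $\xi_{\alpha-1},\xi_\alpha,\xi_{\alpha+1}$. Lemma~\ref{lem_rank} gives $v(W)=0$ in $A[u,y]$. So the $\xi_\alpha$ form a geometric progression of non-zero elements of this domain.

Set $y=1$, and let $K$ be the fraction field of $A$. Write $\xi_1/\xi_0=P/Q$ with $P,Q\in K[u]$ coprime. Then $\xi_eQ^e=\xi_0P^e$, so $Q^e$ divides $\xi_0$ and $P^e$ divides $\xi_e$. Since $\xi_0$ and $\xi_e$ have degree less than $e$ in $u$, both $P$ and $Q$ lie in $K$. The powers $\ell^e$ span $A'_e$. Keeping $\ell_0$ fixed, we conclude that $M\subset K\xi_0$.

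Let $u^I$ be any monomial occurring in $\xi_0$. Taking its coefficient is injective on $M$. Therefore
$$\dim A'_e\leq\dim A_{e-w(I)}\leq\dim A_e.$$
By symmetry $\dim A'_e=\dim A_e$. The Hilbert function of $A$ is strictly increasing, so $I=0$. This proves the claim.

Define $\psi$ by $\varphi(y'^aq')=y^a\psi(q')$. The statement for all $l$ follows, because $\varphi(y'^s)$ is a multiple of $y^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Fix a non-zero $p'\in\C[\ytop']$ of order $a$, and let $p$ and $\psi$ be as in Proposition~\ref{prop_psi}. Then $p\neq0$. Lift $\psi$ and $\psi^{-1}$ to linear maps $\sigma:B'_e\to B_e$ and $\tau:B_e\to B'_e$. We apply Proposition~\ref{prop_compare} to the pairs
$$(\xi_{q'},\xi'_{q'})=(p\,\sigma(q'),\,p'q'),\qquad(\eta_q,\eta'_q)=(pq,\,p'\tau(q)),$$
where $q'$ and $q$ run through bases of $B'_e$ and $B_e$. We regard the elements $o_{\alpha i}$ as a bilinear map $o:B'_e\times B_e\to\C[\ytop]$, and the polynomials $b$ as elements of $\Sym^jB'_e$.

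\emph{Step 1: $o=0$.} We may assume $2e=d$, so that $e\geq2$. Let $\ell_0,\ell\in B'_1$ be linearly independent, and put $q'_\alpha=\ell_0^{e-\alpha}\ell^\alpha$ for $\alpha=0,1,2$. Take $b=q'_0\cdot q'_2-q'_1\cdot q'_1\in\Sym^2B'_e$ and $v'=0$. Equation \eqref{eq_compare} reads
$$v(pq)=p\big(o(q'_0,q)\,\psi(q'_2)-2\,o(q'_1,q)\,\psi(q'_1)+o(q'_2,q)\,\psi(q'_0)\big).$$
By Lemma~\ref{lem_rank}, the left side is zero for all $q\in B_e$. The three elements $\psi(q'_\alpha)\in A_e$ are linearly independent, so $o(\ell_0^e,q)=0$. As the powers $\ell_0^e$ span $B'_e$, we get $o=0$.

\emph{Step 2: $\psi$ preserves equations.} Let $1\leq j\leq d/e$, and let $b\in\Sym^jB'_e$ map to zero in $A'_{je}$. Its image in $B'_{je}$ has the form $\sum g_if'_i$. Hence $b(\xi')=v'(W')$, where
$$v'=p'^{\,j}\sum_ig_i\frac{\partial}{\partial y'_i}.$$
This derivation kills $B'$, so $v'(\eta'_q)=v'(p')\,\tau(q)$.

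The function $v'(p')$ has charge $je-d$. It is zero if $je<d$. If $je=d$, it lies in $\C[\ytop']$ and has order $a+(ja-1)$. In this case $s$ divides $ja-1$, because $(ja-1)d=j(ad-e)$ is divisible by $r$. In both cases Proposition~\ref{prop_psi} gives $p_1\in\C[\ytop]$ with
$$\varphi\big(v'(\eta'_q)\big)=p_1q\qquad\text{in }A[y],\text{ for all }q\in B_e.$$

By Proposition~\ref{prop_compare} and Step 1, we have $b(\xi)=v(W)$ for a derivation $v$ such that $v(pq)=p_1q$ in $A[y]$ for all $q\in B_e$. By Lemma~\ref{lem_rank}, $b(\xi)$ is zero in $A[y]$. Dividing by $p^j$, we see that the image of $b$ under $\Sym^j\psi$ maps to zero in $A_{je}$.

\emph{Step 3: conclusion.} Veronese subrings of Koszul algebras are Koszul \cite{BF}, so $B'^{(e)}=\bigoplus_jB'_{je}$ has quadratic relations. The kernel of $B'^{(e)}\to A'^{(e)}$ is generated in degrees $\lceil d'_i/e\rceil\leq d/e$. Since $d/e\geq2$, Step 2 accounts for all the defining relations of $A'^{(e)}$. So $\psi$ extends to a surjective graded homomorphism $A'^{(e)}\to A^{(e)}$.

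Both rings are domains of dimension $n+1$, so this is an isomorphism. Taking $\Proj$ gives an isomorphism $X\cong X'$ which identifies $eH$ with $eH'$. The Picard group of a Fano variety is torsion free, so it identifies $H$ with $H'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
In both cases $r=N-\sum d_i$ by adjunction.

(1) The defining equations give a presentation of type (P).

(2) The homogeneous coordinate ring of a rational homogeneous variety is Cohen--Macaulay, and it is Koszul by \cite{IM}. The ring $A$ is its quotient by the regular sequence defining $X$. Let $B$ be the quotient by the equations of degree one and two only. It is again Koszul by \cite{BF}. The remaining equations give a presentation of type (K).

Both statements now follow from Theorem~\ref{thm_main}.
\end{proof}

\end{document}
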